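# A regularized refinement method for three-dimensional Euclidean minimum spanning trees in almost-linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

This work concerns the exact computation of Euclidean minimum spanning trees in three dimensions, where the exponent $4/3$ has stood since 1991. We give a deterministic $n^{1+o(1)}$-time algorithm for $n$ points with polynomially bounded integer coordinates, and a Las Vegas algorithm with the same bound for real points of polynomial spread. The method refines blocks of a regularized matrix of squared distances. In each block it omits a rank-one term that lies below the current tolerance, so that the nearly tight pairs can be searched quickly. A new incidence bound for these pairs controls the total size of the blocks. The same running time follows for bichromatic closest pairs, the Hausdorff distance and exact DBSCAN clustering.

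## 1 Introduction

The Euclidean Minimum Spanning Tree (EMST) problem asks for a tree of least total length on $n$ given points. In the plane it is solved in $O(n\log n)$ time [14]. In three dimensions, Yao [15] gave the first subquadratic algorithm. Agarwal, Edelsbrunner, Schwarzkopf and Welzl [1] reached expected time $O((n\log n)^{4/3})$, and Chan and Zheng [6] removed the logarithms. Whether nearly linear time is possible beyond the plane is Problem 5 of The Open Problems Project [8].

The difficulty is concentrated in the Bichromatic Closest Pair (BCP) problem [1, 4], one of a family of problems for which $n^{4/3}$ has been regarded as the natural barrier [10]. Gan and Tao [12] derived a conditional lower bound for DBSCAN from the presumed hardness of its decision version.

We study the following stronger form of that decision problem. Let $A,B\subset\mathbb R^3$ be disjoint nonempty sets with $n$ points in total. Suppose that all distances between distinct points lie in a known interval $[d_{\min},\Phi d_{\min}]$, where $\Phi\ge16$ bounds the *spread*. Given $\lambda$, define the *slack* $s(u,v):=\|u-v\|^2-\lambda$. The task is to compute
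$$
\operatorname{sign}\Big(\min_{u\in A}s(u,v)\Big)\qquad\text{for every }v\in B. \tag{1}
$$
For points of $\{0,\dots,U\}^3$ one may take $d_{\min}=1$ and $\Phi=O(U)$.

Known tools gain little from polynomial spread. Delaunay triangulations have size $O(\Phi^3)$ [11], which is nearly linear only for $\Phi$ close to $n^{1/3}$. Approximation algorithms such as [2] depend polynomially on $1/\varepsilon$, while an exact answer on the grid needs $\varepsilon$ of order $U^{-2}$. Constructing the union of the balls around $A$ is also too slow, since congruent balls can have a union of quadratic complexity [3]. To the best of our knowledge, no bound $n^{4/3-\Omega(1)}$ was known for general polynomially bounded integer coordinates.

We solve (1), BCP and EMST in time
$$
n\,\Psi^{O(1)},\qquad \Psi:=\exp\big((\ln\Phi)^{2/3}(\ln\ln\Phi)^{1/3}\big). \tag{2}
$$
This is $n^{1+o(1)}$ for $\Phi=n^{O(1)}$, and more generally for $\ln\Phi\le(\ln n)^{3/2-\Omega(1)}$. Real inputs of unrestricted spread are not covered.

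The design resembles an idea of Cipolla, Gondzio and Zanetti [7], developed for an interior point method for optimal transport. They regularize a matrix by a shift, omit the rank-one terms whose weight is small compared with a decreasing parameter $\mu$, and treat the omission as an inexactness that their convergence analysis tolerates. Our method performs analogous operations on the slack matrix, without any Newton steps. That matrix has rank at most five. Omitting one term leaves rank four, where convex hull queries are fast.

### 1.1 Contribution and organization

- Section 2 describes an outer loop over blocks of the slack matrix and an inexact step that splits one block.
- Section 3 proves correctness and expresses the total size of the blocks through one combinatorial quantity $\kappa$.
- Section 4 bounds $\kappa$. This incidence theorem is the main new ingredient. Its pigeonholing over scales is modelled on the uniformization arguments of geometric measure theory, see e.g. [13].
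- Section 5 constructs the sparsified slack, verifies the inexactness requirement and proves the bound (2) for problem (1).
- Section 6 derives the results for BCP, Hausdorff distance, EMST and DBSCAN. It also shows that point sets of polynomial spread have $n^{1+o(1)}$ bichromatic closest pairs. For such sets this improves the $O(n^{4/3})$ bound of Edelsbrunner and Sharir [9].

### 1.2 Notation

Norms are Euclidean, cubes are axis-parallel and half-open, and all implied constants are absolute. Problem (1) is trivial unless $d_{\min}\le\sqrt\lambda\le\Phi d_{\min}$. We therefore rescale so that $\lambda=1$; distinct points are then at least $1/\Phi$ apart.

The method has an integer parameter $r\ge r_0$, and we set
$$
\rho:=\big\lceil\exp\sqrt{\ln r\,\ln\ln r}\,\big\rceil,\qquad \alpha_0:=\frac1{100\rho}.
$$
The constant $r_0$ is large enough that $2000\le\rho\le r/100$ for all $r\ge r_0$. Time is measured on a real RAM with square roots. Remark 1 covers bit complexity.

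## 2 Computational Framework

### 2.1 Refinement of blocks

The method works on pairs of small clusters at distance close to one.

**Definition 1.** A *block* consists of sets $P\subseteq A$ and $Q\subseteq B$, together with cubes of sides $\alpha,\beta\le\alpha_0$ containing $P$ and $Q$ respectively, such that
$$
\big|\,\|u-v\|-1\,\big|\le8\alpha_0\qquad\text{for all }(u,v)\in P\times Q. \tag{3}
$$
Its *size* is $|P|+|Q|$. Each of its two cubes is divided into $r^3$ equal *subcubes*. Its *tolerance* and *regularized slack* are
$$
\mu:=\alpha^2\beta^2/r^8,\qquad S(u,v):=s(u,v)+\mu/2 .
$$

The outer loop keeps a list of blocks and a label $\ell(v)\in\{-1,0,1\}$ for each $v\in B$.

**Algorithm 1 (outer loop).**

1. Set all labels to $1$ and form a grid of side $\alpha_0$.
2. For each ordered pair of cells at distance at most $1$, let $P$ be the points of $A$ in the first and $Q$ the points of $B$ in the second. If both are nonempty, let $d$ be the distance of an arbitrary pair in $P\times Q$.
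   - If $d\le1-4\alpha_0$, give all of $Q$ the label $-1$.
   - If $|d-1|<4\alpha_0$, add $(P,Q)$ to the list.
3. While the list is nonempty, remove a block $(P,Q)$.
   - If $|P|=1$ or $|Q|=1$, set $\ell(v):=\min\{\ell(v),\operatorname{sign}s(u,v)\}$ for all its pairs.
   - Otherwise add to the list the blocks returned by Algorithm 2.

### 2.2 Inexact splitting step

To split a block, we first trim it to two thin slabs. From then on the slack is read only through an approximation $\tilde s$.

**Assumption 1.** For every pair that remains after Line 1 of Algorithm 2, $|\tilde s(u,v)-s(u,v)|\le\mu/4$.

**Algorithm 2 (splitting a block).**

1. Let $e$ be the unit vector along $v_0-u_0$ for some $(u_0,v_0)\in P\times Q$. Put $\omega:=12\max\{\alpha,\beta\}^2$ and $H:=\max_{u\in P}\langle u,e\rangle$.
   - Label with $-1$ and delete each $v$ with $\langle v,e\rangle\le H+1-\omega$.
   - Delete each $v$ with $\langle v,e\rangle>H+1$ and each $u$ with $\langle u,e\rangle\le H-\omega$.
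2. Label with $-1$ and delete each $v$ such that $\tilde s(u,v)<-\mu/4$ for some $u\in P$.
3. Call a remaining pair *active* if $\tilde s(u,v)\le\mu/4$. For each subcube $I$ of the first cube and $J$ of the second, find an inclusion-maximal matching $M_{IJ}$ of active pairs in $I\times J$. Let $Z:=\bigcup_{I,J}M_{IJ}$.
4. Let $Q_I$ be the points of $Q$ matched to a point of $I$, and $P_J$ the points of $P$ matched to a point of $J$. Return all blocks $(P\cap I,Q_I)$, with sides $(\alpha/r,\beta)$, and all blocks $(P_J,Q\cap J)$, with sides $(\alpha,\beta/r)$. Omit blocks in which a set is empty.

Deletions affect only the current block. Each split divides $\mu$ by $r^2$. The analysis uses only the following properties of $Z$.

**Definition 2.** In a block $(P,Q)$, call $u$ and $v$ *partners* if $(u,v)\in Z$. The set $Z\subseteq P\times Q$ is *tight* if

- $S\ge0$ on $P\times Q$ and $S\le\mu$ on $Z$;
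- every point has at most one partner in each subcube of the opposite cube.

Let $\kappa=\kappa(r)$ be the supremum of $|Z|/(|P|+|Q|)$ over all tight sets in all blocks of all inputs.

## 3 Convergence and complexity

We first check that trimming is safe. Write $h(u,v):=\langle v-u,e\rangle$.

**Lemma 1.** Every point labelled in Line 1 of Algorithm 2 has negative slack with some $u\in P$. Every eliminated pair whose point $v$ is not labelled there has positive slack. All remaining pairs satisfy $|h(u,v)-1|<\omega$.

*Proof.* The vector $v-u$ differs from $v_0-u_0$ by at most $\sqrt3(\alpha+\beta)\le\sqrt\omega$. Hence $h>0$ by (3), and
$$
h(u,v)^2\le\|u-v\|^2\le h(u,v)^2+\omega .
$$
Let $u^*$ attain $H$. A labelled $v$ has $0<h(u^*,v)\le1-\omega$, so $\|u^*-v\|^2<h(u^*,v)+\omega\le1$. The other eliminated pairs have $h>1$. The remaining points satisfy $\langle u,e\rangle\in(H-\omega,H]$ and $\langle v,e\rangle\in(H+1-\omega,H+1]$, which gives the last claim. ∎

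The next result shows that the inexactness does not affect the output.

**Theorem 1.** Under Assumption 1, Algorithm 1 terminates and its labels are the signs (1). Every set $Z$ formed in Line 3 of Algorithm 2 is tight in the block that remains after Line 2.

*Proof.* In Line 2 of Algorithm 1, all distances in $P\times Q$ differ from $d$ by less than $4\alpha_0$. So the labels given there are correct, the listed pairs of sets satisfy (3), and the ignored pairs have positive slack. Condition (3) passes to subsets.

Put $k_0:=\lceil\ln\Phi/\ln r\rceil$. A cube that has been subdivided $k_0$ times has side less than $1/(2\Phi)$, so it contains at most one point. Thus no chain of splits is longer than $2k_0$, and the algorithm terminates.

A point labelled in Line 2 of Algorithm 2 has $s\le\tilde s+\mu/4<0$ for some $u$. Together with Lemma 1, this shows that no label falls below the true sign.

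Conversely, let $s(u,v)\le0$ and suppose that $v$ never receives the label $-1$. Then $(u,v)$ lies in an initial block. Whenever a block containing it is split, it survives Lines 1 and 2, and it is active by Assumption 1. Let $u\in I$ and $v\in J$. By maximality $M_{IJ}$ covers $u$ or $v$, so the pair lies in $(P_J,Q\cap J)$ or in $(P\cap I,Q_I)$. It is therefore eventually inspected, and $\ell(v)\le\operatorname{sign}s(u,v)$.

Finally, after Line 2 all pairs have $s\ge-\mu/2$, and active pairs have $s\le\mu/2$. Since each $M_{IJ}$ is a matching, $Z$ is tight. ∎

### 3.1 Total size of the blocks

Points are duplicated only through $Z$, so $\kappa$ controls the growth of the list.

**Theorem 2.** The blocks processed by Algorithm 1 have total size $O\big(n\rho^3k_0(1+2\kappa)^{2k_0}\big)$.

*Proof.* Each grid cell is within distance $1$ of $O(\rho^3)$ cells, so the initial blocks have total size $O(n\rho^3)$. In a split, $\sum_I|Q_I|\le|Z|$ and $\sum_J|P_J|\le|Z|$. The returned blocks thus have total size at most $|P|+|Q|+2|Z|\le(1+2\kappa)(|P|+|Q|)$. There are at most $2k_0$ generations of splits. ∎

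## 4 Properties of the regularized slack matrix

In this section we prove that $\kappa=r^{o(1)}$. Fix a block $(P,Q)$ and a nonempty tight set $Z$. The partners of a point of $P$ form its *row*, and the partners of a point of $Q$ form its *column*.

The argument plays two inequalities against each other. Both come from one identity, which is specific to three dimensions.

**Lemma 2.** Let $(u,v)\in P\times Q$, and let $t,w$ be orthonormal vectors orthogonal to $v-u$. Let $p_1,p_2$ be partners of $v$, and let $q_1,q_2$ be partners of $u$. Suppose that convex weights $a_1,a_2$ and $b_1,b_2$ satisfy
$$
\sum_i a_i\langle p_i-u,t\rangle=0,\qquad\sum_j b_j\langle q_j-v,w\rangle=0 .
$$
Define
$$
X:=\sum_i a_i\|p_i-u\|^2,\quad Y:=\sum_j b_j\|q_j-v\|^2,\quad K:=\sum_{i,j}a_ib_jS(p_i,q_j).
$$
Then

(a) $S(u,v)\le2XY+5\mu$;

(b) if $(u,v)\in Z$, then $K\ge XY/4-2\mu$.

*Proof.* Put $x:=\sum a_ip_i-u$ and $y:=\sum b_jq_j-v$. Put also
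$$
\sigma:=S(u,v),\qquad E:=\sum a_iS(p_i,v),\qquad F:=\sum b_jS(u,q_j).
$$
Expanding the squares gives
$$
2\langle x,v-u\rangle=X+\sigma-E,\qquad -2\langle y,v-u\rangle=Y+\sigma-F,
$$
$$
K-E-F+\sigma=-2\langle x,y\rangle .
$$
The vectors $t,w,v-u$ form an orthogonal basis, with $x\perp t$ and $y\perp w$. Only the components along $v-u$ therefore contribute to $\langle x,y\rangle$, and
$$
K-E-F+\sigma=\frac{(X+\sigma-E)(Y+\sigma-F)}{2\|u-v\|^2}. \tag{4}
$$

Tightness gives $K,\sigma\ge0$ and $0\le E,F\le\mu$. By Definition 1, each of $X,Y,\sigma,\mu$ is at most $1/8$, and the denominator in (4) lies in $[1,4]$. The numerator differs from $XY$ by at most $(\sigma+\mu)(X+Y+\sigma+\mu)\le(\sigma+\mu)/2$. Hence
$$
\frac{XY}4-\frac{\sigma+\mu}2\le K-E-F+\sigma\le XY+\frac{\sigma+\mu}2 .
$$
The right inequality, with $K\ge0$ and $E+F\le2\mu$, gives (a). The left one, with $\sigma\le\mu$ and $E,F\ge0$, gives (b). ∎

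To apply the lemma at several pairs, we need nearly identical frames. Let $e$ be the unit vector along $v_0-u_0$ for one pair of the block. For any pair $(u,v)$, with $\nu:=(v-u)/\|v-u\|$, Definition 1 gives
$$
\|(v-u)-e\|\le12\alpha_0,\qquad\|\nu-e\|\le20\alpha_0=\frac1{5\rho}. \tag{5}
$$
In the plane $e^\perp$, choose unit vectors $t_1,t_2,t_3$ at angles $0^\circ,60^\circ,120^\circ$. Let $w_k$ be $t_k$ turned by $90^\circ$ in that plane. The smallest rotation taking $e$ to $\nu$ maps $(t_k,w_k)$ to a pair that we call the *$k$-th frame at $(u,v)$*. By (5), this rotation moves each unit vector by at most $1/(5\rho)$.

Let $L$ be the least integer with $2(3/\rho)^L\le1/r$, so that $L=O(\ln r/\ln\rho)$. For $0\le i<L$, the numbers $2\beta(3/\rho)^i$ are the *row scales* and the numbers $2\alpha(3/\rho)^i$ are the *column scales*. They exceed $\beta/r$ and $\alpha/r$ respectively.

**Definition 3.** A *spindle* of scale $D$ in the unit direction $f$ is a sequence of five points $z_{-2},\dots,z_2$ of diameter at most $D$, whose projections $\pi_j:=\langle z_j,f\rangle$ satisfy
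$$
\pi_{j+1}-\pi_j\ge D/\rho\quad(-2\le j\le1),\qquad \min\{\pi_2-\pi_1,\ \pi_{-1}-\pi_{-2}\}\ge4(\pi_1-\pi_{-1}).
$$
Its *centre* is $z_0$.

The next lemma finds a spindle in every large part of a row or column.

**Lemma 3.** There is a number $\Lambda=(\ln\rho)^{O(L)}$ with the following property. Let $k\ne l$. Any set of more than $\Lambda$ points in one row contains a spindle of some row scale in direction $w_k$ or $w_l$. Any set of more than $\Lambda$ points in one column contains a spindle of some column scale in direction $t_k$ or $t_l$.

*Proof.* We treat rows; columns are symmetric. Let $T$ be a subset of the row of $u$ with no such spindle. Let $D$ be a row scale, and let $T'\subseteq T$ be nonempty and of diameter at most $D$.

Project $T'$ on $w_k$. Let $\pi_0$ be the least projection, and let $\pi_{j+1}$ be the least projection that is at least $\pi_j+D/\rho$. Let $\pi_m$ be the last value obtained. The intervals $[\pi_j,\pi_j+D/\rho)$ cover all projections.

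For $2\le j\le m-2$, the points with indices $0,j-1,j,j+1,m$ do not form a spindle. Therefore
$$
4(\pi_{j+1}-\pi_{j-1})>\min\{\pi_{j-1}-\pi_0,\ \pi_m-\pi_{j+1}\}.
$$
The increasing ratios $\varphi_j:=(\pi_j-\pi_0)/(\pi_m-\pi_j)$ thus satisfy $\varphi_{j+1}\ge\frac54\varphi_{j-1}$. They lie in $[1/\rho,\rho]$ for $1\le j\le m-1$, so $m=O(\ln\rho)$. The same holds for $w_l$.

For $v,v'\in T'$ we have $S(u,v)-S(u,v')=\langle v-v',(v-u)+(v'-u)\rangle$. By (5) and $D>\beta/r$,
$$
|\langle v-v',e\rangle|\le\mu/2+12\alpha_0D\le D/\rho .
$$
A vector whose projections on $w_k$, $w_l$ and $e$ are at most $D/\rho$ in absolute value has norm at most $\sqrt5D/\rho$. Hence $T'$ splits into $O(\ln^2\rho)$ sets of diameter at most $3D/\rho$.

Start from $T$, whose diameter is at most $2\beta$, and apply this $L$ times. We obtain $(\ln\rho)^{O(L)}$ sets of diameter at most $\beta/r$. Each meets at most eight subcubes, so by tightness it has at most eight points. ∎

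We can now prove the incidence bound. If $Z$ is large, pigeonholing yields a pair $(u,v)$ at the centre of a row spindle and a column spindle, such that the neighbouring columns contain close copies of the column spindle. Lemma 2(b) forces a large slack at one of four corners, while Lemma 2(a) makes all four slacks small.

**Theorem 3.** $\kappa\le\exp O\big(\sqrt{\ln r\,\ln\ln r}\big)$.

*Proof.* For $(u,v)\in Z$, a row scale $D$ and a direction $f\in\{\pm w_1,\pm w_2,\pm w_3\}$, define the *reach*
$$
R_{D,f}(u,v):=\max\{\langle v'-v,f\rangle:\ (u,v')\in Z,\ \|v'-v\|\le D\}\in[0,D].
$$
The *profile* of $(u,v)$ is the list of the $6L$ integers $\lfloor\log_2(1+\rho R_{D,f}(u,v)/D)\rfloor$. There are at most $N_1:=(2+\log_2\rho)^{6L}$ profiles. Let $Z_1\subseteq Z$ be a largest class of pairs with equal profile.

Call $(u,v)\in Z_1$ *$k$-central* if $u$ is the centre of a spindle of some column scale, in direction $t_k$, contained in $\{u':(u',v)\in Z_1\}$. Fix $v$ and $k\neq l$. The points $u$ for which $(u,v)\in Z_1$ is neither $k$-central nor $l$-central contain no spindle in either direction. By Lemma 3 there are at most $\Lambda$ of them. So all but $3\Lambda|Q|$ pairs of $Z_1$ are central for at least two indices.

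For each such pair $(u,v)$, fix two of these indices and one spindle for each. The *type* of the pair records the two indices and, for each of the two spindles $u_{-2},\dots,u_2$:

- its scale $D'$;
- the cells containing the four vectors $u_j-u$, $j\neq0$, in the origin-based grid of side $D'/\rho^6$.

There are at most $N_2:=3L^2(4\rho^6)^{24}$ types. Let $Z_2$ be a largest class of pairs with equal type. We will show that
$$
|Z_2|\le\Lambda|P|. \tag{6}
$$

Suppose not. Then some $u$ has more than $\Lambda$ partners in $Z_2$. By Lemma 3 they contain a spindle $v_{-2},\dots,v_2$ of a row scale $D$ in direction $w_k$, where $k$ is one of the two indices of the type. Put $v:=v_0$. Let $u_{-2},\dots,u_2$ be the spindle fixed for $(u,v)$ in direction $t_k$. Its centre is $u$, and we denote its scale by $D'$.

**Claim 1.** Some $i,j\in\{-1,1\}$ satisfy $S(u_i,v_j)\ge (DD')^2/(4\rho^4)-2\mu$.

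Let $(t,w)$ be the $k$-th frame at $(u,v)$. We have $\pm\langle u_{\pm1}-u,t\rangle\ge D'/\rho-D'/(5\rho)>0$, and likewise $\pm\langle v_{\pm1}-v,w\rangle>0$. So the weights of Lemma 2 exist for the partners $u_{\pm1}$ and $v_{\pm1}$. Since $X\ge(D'/\rho)^2$ and $Y\ge(D/\rho)^2$, the claim follows from Lemma 2(b).

**Claim 2.** All $i,j\in\{-1,1\}$ satisfy $S(u_i,v_j)\le136\,(DD')^2/\rho^5+5\mu$.

We take $i=j=1$. The other cases follow by reversing one or both spindles together with their directions. Let $(t,w)$ now be the $k$-th frame at $(u_1,v_1)$.

We first choose two partners of $v_1$. The pairs $(u,v_1)$ and $(u,v)$ have the same type. Hence $v_1$ has partners $u_1',u_2'$ within distance $2D'/\rho^6$ of $u_1,u_2$ respectively. The point $u$ is also a partner of $v_1$. The spindle inequalities and (5) give
$$
\langle u-u_1,t\rangle\le-\frac{D'}{2\rho},\qquad \langle u_2'-u_1,t\rangle\ge\frac{D'}{2\rho},\qquad |\langle u_1'-u_1,t\rangle|\le\frac{2D'}{\rho^6}.
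$$
Take $p_1:=u_1'$. Take $p_2:=u$ if $\langle u_1'-u_1,t\rangle\ge0$, and $p_2:=u_2'$ otherwise. The weights of Lemma 2 then exist, with $a_2\le4/\rho^5$. Since $\|p_2-u_1\|\le2D'$,
$$
X\le\Big(\frac{2D'}{\rho^6}\Big)^2+\frac4{\rho^5}(2D')^2\le\frac{17D'^2}{\rho^5}.
$$

We next choose two partners of $u_1$. Put $g:=\langle v_1-v,w_k\rangle\ge D/\rho$. The point $v_2$ shows that $R_{D,w_k}(u,v)\ge5g$. The pairs $(u_1,v)$ and $(u,v)$ both lie in $Z_1$, so they have the same profile. Thus
$$
R_{D,w_k}(u_1,v)\ge\frac{5g-D/\rho}2\ge2g .
$$
So $u_1$ has a partner $v'$ with $\|v'-v_1\|\le2D$ and $\langle v'-v_1,w_k\rangle\ge D/\rho$. Its partner $v$ satisfies $\|v-v_1\|\le D$ and $\langle v-v_1,w_k\rangle\le-D/\rho$. Replacing $w_k$ by $w$ changes these projections by at most $2D/(5\rho)$, so their signs remain opposite. The weights therefore exist for $q_1:=v$ and $q_2:=v'$, and $Y\le4D^2$. Lemma 2(a), applied at $(u_1,v_1)$, proves the claim.

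Since $\rho\ge2000$, the two claims give
$$
\frac{(DD')^2}{8\rho^4}\le7\mu=\frac{7\alpha^2\beta^2}{r^8}.
$$
As $DD'>\alpha\beta/r^2$, this forces $r^4<56\rho^4$, contradicting $r\ge100\rho$. So (6) holds, and
$$
|Z|\le N_1\big(3\Lambda|Q|+N_2\Lambda|P|\big).
$$
Finally, $\ln(N_1N_2\Lambda)=O(L\ln\ln\rho+\ln\rho)=O(\sqrt{\ln r\,\ln\ln r})$. ∎

## 5 Sparsification of the slack matrix

It remains to construct an approximation $\tilde s$ for which Lines 2 and 3 of Algorithm 2 are cheap. Let $e$, $\omega$ and $h$ be as in Lemma 1, and suppose first that $\alpha\le\beta$.

Divide the first cube into *fine cells* of side $\alpha/(12r^4)$. These refine its subcubes. After Line 1, fix an anchor $p\in P$ in each nonempty fine cell. For $u$ in the cell of $p$, put $x:=u-p$. Then
$$
s(u,v)=\underbrace{s(p,v)-\big\langle 2x-\|x\|^2e,\ v-p\big\rangle}_{=:\ \tilde s(u,v)}+\|x\|^2\big(1-h(p,v)\big). \tag{7}
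$$
Within each fine cell, $\tilde s$ is thus obtained by omitting one rank-one term. If $\beta<\alpha$, we exchange the roles of $P$ and $Q$ and replace $e$ by $-e$.

The omitted term stays within the inexactness allowed in Section 3.

**Lemma 4.** The function $\tilde s$ satisfies Assumption 1.

*Proof.* Let $\alpha\le\beta$. Then $\|x\|^2\le\alpha^2/(48r^8)$, and Lemma 1 gives $|1-h(p,v)|<12\beta^2$. The product is at most $\mu/4$. The other case is symmetric. ∎

For fixed $v$ and a fixed fine cell, $\tilde s(u,v)$ is an affine function of the point $2x-\|x\|^2e\in\mathbb R^3$. It can therefore be minimized with the following data structure.

**Theorem 4 (Chan [5]).** A set of at most $m$ points in $\mathbb R^3$ can be maintained deterministically under insertions, deletions, and queries for a point minimizing a given linear function, in amortized time $(\log m)^{O(1)}$ per operation.

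**Lemma 5.** Algorithm 2 runs in time $(|P|+|Q|)\,(r\log n)^{O(1)}$.

*Proof.* Call the side with the fine cells the *stored* side and the other the *query* side. Keep one structure from Theorem 4 for each of the $r^{O(1)}$ fine cells. Given a query point and a cell, it returns a stored point minimizing $\tilde s$. Anchors stay fixed even when deleted.

If $Q$ is the query side, Line 2 needs one query per point and cell. If $Q$ is stored, then for each $u$ and each cell we delete minimizers until the cell is empty or the minimum is at least $-\mu/4$. Each extra query is charged to a deletion.

For each pair $(I,J)$ in Line 3, build fresh structures for the remaining points of the stored subcube. Scan the points of the other subcube. If a scanned point forms an active pair with a stored point, match the two and delete the stored point. The resulting matching is maximal. In total we use $r^{O(1)}(|P|+|Q|)$ operations, and Lines 1 and 4 take no more. ∎

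Combining the size bound with the cost of one step gives the complexity of the whole method.

**Theorem 5.** Problem (1) can be solved deterministically in time $n\Psi^{O(1)}$.

*Proof.* Take $r:=\max\{r_0,\lceil\Psi\rceil\}$. Correctness follows from Theorem 1 and Lemma 4. By Theorem 3,
$$
k_0\ln(1+2\kappa)=O\Big(\Big(1+\frac{\ln\Phi}{\ln r}\Big)\sqrt{\ln r\,\ln\ln r}\Big)=O(\ln\Psi).
$$
By Theorem 2, the blocks have total size $n\Psi^{O(1)}$. Blocks with a single point on one side take linear time, and Lemma 5 covers the others. Grid cells are located by binary search and sorting. A packing argument gives $n=O(\Phi^3)$, so all factors polylogarithmic in $n$ or $\Phi$ are absorbed. ∎

**Remark 1.** Suppose that the points lie in $\{0,\dots,U\}^3$ and that $\lambda$ is an integer before rescaling. Every test is then the sign of a constant-size expression in $O(\log U)$-bit rationals and two square roots, namely $\sqrt\lambda$ and the norm that defines $e$. Such a sign is found exactly by squaring. Theorem 5 therefore also bounds the number of bit operations.

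## 6 Results for proximity problems

In this section, all running times are deterministic for points of $\{0,\dots,U\}^3$ with $\Phi=O(U)$. For real points of spread at most $\Phi$, they are expected times and the output is always correct.

### 6.1 Closest pairs and Hausdorff distance

A search over $\lambda$ turns the decision procedure into an optimization procedure.

**Corollary 1.** A bichromatic closest pair of two sets in $\mathbb R^3$, and their Hausdorff distance, can be computed in time $n\Psi^{O(1)}$.

*Proof.* Put $d(v):=\min_{u\in A}\|u-v\|^2$. Common points of the two sets have $d(v)=0$; they are found by sorting and removed from $B$. One call to Theorem 5 compares all values $d(v)$ with a given $\lambda$.

For integer points, binary search finds the least and the largest value in $O(\log U)$ calls. For real points, randomized selection uses $O(\log n)$ pivots in expectation, and each pivot value $d(v)$ is computed directly in $O(n)$ time. A final scan of $A$ gives the closest pair. For the Hausdorff distance, repeat with the two original sets exchanged. ∎

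### 6.2 Minimum spanning trees

We use a grid version of the standard reduction to closest pairs [1, 4].

**Theorem 6.** A Euclidean minimum spanning tree of $n$ points in $\mathbb R^3$ can be computed in time $n\Psi^{O(1)}$. For integer coordinates bounded by $n^{O(1)}$, this is deterministic time $n^{1+o(1)}$.

*Proof.* For $0\le i\le\log_2\Phi$, form a grid of side $\delta=2^{i-1}d_{\min}$. For every two distinct nonempty cells at distance at most $4\delta$, compute a closest pair between them and add it as an edge to a graph $G$. Each point takes part in $O(\log\Phi)$ calls to Corollary 1, and $G$ has $O(n\log\Phi)$ edges.

We show, by induction over the sorted distances, that any two points $u,v$ are joined in $G$ by a path with edges of length at most $\|u-v\|$. Choose the grid with $2\delta\le\|u-v\|<4\delta$. Its cells have diameter less than $\|u-v\|$, so $u$ and $v$ lie in distinct cells. The edge $u'v'$ computed for these cells has length at most $\|u-v\|$. Induction supplies the paths from $u$ to $u'$ and from $v'$ to $v$.

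Thus $G$ and the complete graph have the same components at every length threshold. Kruskal's algorithm on $G$ therefore returns an EMST. ∎

### 6.3 Density-based clustering

In DBSCAN with radius $\varepsilon$ and threshold $k$, a *core point* has at least $k$ input points within distance $\varepsilon$. The clusters are the components of the graph joining core points at distance at most $\varepsilon$. Any other point is attached to each cluster with a core point within distance $\varepsilon$ of it.

**Corollary 2.** Exact DBSCAN in $\mathbb R^3$ can be computed in time $O(kn)+n\Psi^{O(1)}$.

*Proof.* We follow the grid reduction in [12], with cells of side $\varepsilon/2$. A cell with at least $k$ points contains only core points. Each point of any other cell is compared with all points in the $O(1)$ nearby cells. This takes $O(kn)$ time in total, identifies the remaining core points, and lists the neighbours of all non-core points.

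Core points in one cell belong to one cluster. Whether two nearby cells contain core points within distance $\varepsilon$ of each other is an instance of (1). These instances have total size $O(n)$. ∎

### 6.4 The number of closest pairs

Theorem 3 also has a purely combinatorial consequence.

**Corollary 3.** Two disjoint sets in $\mathbb R^3$ with $n$ points in total and spread at most $\Phi$ have at most $n\exp O(\sqrt{\ln\Phi\,\ln\ln\Phi})$ bichromatic closest pairs.

*Proof.* Scale the least bichromatic distance to $1$ and take $r:=\max\{r_0,\lceil\Phi\rceil\}$. Every closest pair lies in an initial block of Algorithm 1, and these blocks have total size $O(n\rho^3)$. We have $s\ge0$ everywhere, and each subcube holds at most one point. So the closest pairs in each block form a tight set, and their total number is $O(n\rho^3\kappa)$. ∎

## 7 Conclusion

Exact Euclidean minimum spanning trees in three dimensions can be computed in almost-linear time whenever the spread is polynomial. The same holds for bichromatic closest pairs, the Hausdorff distance and DBSCAN with a fixed threshold. The method combines a sparsified slack matrix, whose error is tied to a decreasing tolerance, with an incidence bound for nearly tight pairs.

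Any inputs on which these problems need $n^{4/3}$ time must therefore have superpolynomial spread. Removing the dependence on the spread remains open, as does dimension four, where identity (4) acquires an additional term. The constants in the analysis are large, and we make no claim of practical efficiency.
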